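\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\gon}{\operatorname{gon}}
\newcommand{\cg}{\operatorname{conn.gon}}
\newcommand{\irr}{\operatorname{irr}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sgn}{\operatorname{sgn}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ques}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}
\title[Connecting gonality of symmetric products]{On the connecting gonality of symmetric products of curves}
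\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a very general complex curve of genus $g$. The connecting gonality of the symmetric product $C^{(n)}$ is the least gonality of a curve joining two general points of $C^{(n)}$. We prove that, for every fixed $n$, it has order $g^n$. More generally, we show that a curve with $n$ distinct non-constant maps to very general curves has gonality at least a constant multiple of the product of the genera of the targets. The proof uses a bound, uniform in the rank, for the number of sections of a semistable bundle of small slope.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

Let $C$ be a complex projective curve of genus $g\ge2$, smooth and irreducible, and let $C^{(n)}$ be its $n$-th symmetric product. The gonality of a curve has several generalisations to higher dimension \cite{bdelu}. Two of these are the covering gonality and the connecting gonality, which are the least gonalities of curves passing through one and two general points respectively. The covering gonality of $C^{(n)}$ is at most $\gon(C)$, with equality for $n\le4$ and $g\ge n+4$ \cite{b,bp}. Much less is known about the connecting gonality. It is at most $\gon(C)^n$, and Bastianelli and Picco \cite{bp} showed that, for $2\le n\le4$ and sufficiently general $C$, it is larger than $\gon(C)$. For very general $C$, we know of no published lower bound which is more than linear in $g$.

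There is a similar gap for products of different curves. Lazarsfeld and Martin conjectured that a curve dominating two very general curves of genera $g_1$, $g_2$ has gonality at least $ag_1g_2$ for some absolute constant $a>0$ \cite[Conjecture C]{lm} (see also \cite{cm2}). Multiplicative formulae for related invariants of products and symmetric squares have been obtained for curves of prescribed gonality \cite{cm,imz}. In this paper we determine the order of growth of the connecting gonality of symmetric products, and of products, of very general curves for any number of factors.

Section \ref{prelim} contains definitions and some preliminary results. Among these is a lower bound for the slopes of the bundles which contribute to the higher rank Clifford indices of a very general curve (Proposition \ref{propcliff}). In Section \ref{conditions} we use this to show that a finite set with large Seshadri constant in a product of curves imposes almost independent conditions on canonical forms (Proposition \ref{propupper}). In Section \ref{relations} we prove an inequality in the opposite direction: the fibres of a pencil on a curve in the product satisfy many linear relations, because the curve deforms with the factors (Proposition \ref{proplower}). The two estimates are compared in Section \ref{bound}, by induction on the number of factors.

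The main results are deduced in Section \ref{products}. The basic statement is

\medskip
\noindent{\bf Theorem \ref{thmmain}.} {\em For every $n\ge1$ there is a constant $c_n>0$ with the following property. Let $C_1,\ldots,C_s$ be very general curves of genus $\ge2$. Suppose that a curve $Y$ possesses $n$ distinct non-constant morphisms $\pi_j:Y\to X_j$, where each $X_j$ is one of $C_1,\ldots,C_s$ and has genus $g_j$. Then
$$
\gon(Y)\ge c_n\,g_1\cdots g_n\quad\mbox{and}\quad\deg\pi_1\ge c_n\,g_2\cdots g_n.
$$}

\noindent The curves $X_j$ need not be different. When they all coincide, we obtain

\medskip
\noindent{\bf Theorem \ref{thmsym}.} {\em If $C$ is a very general curve of genus $g\ge2$, then
$$
\frac{c_n}{n!}\,g^n\le\cg(C^{(n)})\le\left[\frac{g+3}2\right]^n.
$$}

\noindent When they are all different, we find that the connecting gonality of a product of $n$ very general curves has the order of the product of the genera (Theorem \ref{thmprod}). The conjecture of Lazarsfeld and Martin is the case of two factors. Our constants are very small, and we do not determine exact values. Some questions about these are raised in Section \ref{further}.

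Except in the proof of Lemma \ref{lemfrob}, we work over $\CC$. Curves are smooth, irreducible and projective unless they are given as subvarieties, in which case gonality refers to the normalisation. The slope of a vector bundle $F$ on a curve is written $\mu(F)$, and $[x]$ is the integer part of $x$.

\section{Definitions and preliminaries}\label{prelim}

The {\em connecting gonality} $\cg(V)$ of an irreducible projective variety $V$ is the least $c$ such that two general points of $V$ lie on an irreducible curve of gonality $\le c$. The {\em degree of irrationality} $\irr(V)$ is the least degree of a dominant rational map from $V$ to $\PP^{\dim V}$. Pulling back lines gives
\begin{equation}\label{eqirr}
\cg(V)\le\irr(V).
\end{equation}

Curves $C_1,\ldots,C_s$ are {\em very general} if the corresponding point of the product of the moduli spaces lies outside a suitable countable union of proper closed subvarieties. Recall that a very general curve of genus $g$ has gonality $\left[\frac{g+3}2\right]$. In order to treat products and symmetric products together, we write
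$$
\Gamma:=C_1\sqcup\cdots\sqcup C_s
$$
for the disjoint union of very general curves of genus $\ge2$.

\begin{lem}\label{lemdef}
Let $Y$ be a curve with finitely many non-constant morphisms $\pi_j$, each with target $\Gamma$ or $\PP^1$. Then there exist a pointed complex manifold $(B,o)$ and smooth proper families $\cC\to B$, $\cY\to B$ with fibres $\Gamma$, $Y$ over $o$, such that
\begin{enumerate}
\item[(i)] each $\pi_j$ extends to a finite $B$-morphism $\Pi_j$ from $\cY$ to $\cC$ or $\PP^1\times B$,
\item[(ii)] the Kodaira--Spencer map $T_oB\to H^1(T_\Gamma)$ is an isomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
Let $M$ be the product of the moduli spaces with level $3$ structure. The data consisting of a point of $M$, a curve $Y$ and morphisms $\pi_j$ occur in countably many algebraic families, with base varieties $S\to M$. By generic smoothness and noetherian induction, we can subdivide these so that each $S$ is irreducible and $S\to M$ is either smooth or not dominant. A very general point of $M$ is not in the image of any $S$ of the second kind. So our data occur in a family of the first kind, and we take for $B$ a local analytic section of $S\to M$ through the given point.
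\end{proof}

We shall consider products
$$
X=X_1\times\cdots\times X_k,
$$
where $X_j$ is a component of $\Gamma$ of genus $g_j$ and repetitions are allowed. For $I\subset\{1,\ldots,k\}$, put
$$
X_I:=\prod_{j\in I}X_j,\qquad G_I:=\prod_{j\in I}g_j,\qquad G:=g_1\cdots g_k.
$$
An {\em $I$-slice} is a copy of $X_I$ in $X$ obtained by fixing the coordinates outside $I$. A line bundle $M$ on $\Gamma$ gives a line bundle $M_X:=M|_{X_1}\boxtimes\cdots\boxtimes M|_{X_k}$ on $X$. We write $K$ for the canonical bundle of $\Gamma$.

Fix a reduced divisor $Q$ on $\Gamma$ having degree $6g-2$ on each component of genus $g$. The line bundle
$$
L:=T_\Gamma(Q)
$$
then has degree $4g$ on such a component. For any subset $S\subset X$, we denote by $h(S)$ the codimension in $H^0(L_X)$ of the space of sections vanishing on $S$.

Suppose that $X=X_I\times X_J$ and that $w_1,\ldots,w_r\in X_J$ impose independent conditions on $L_{X_J}$. Let $S_a\subset X_I$ be the fibre of $S$ over $w_a$. Using sections of $L_{X_J}$ which are non-zero at just one $w_a$, we see that
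\begin{equation}\label{eqslices}
h(S)\ge h(S_1)+\cdots+h(S_r).
\end{equation}

For a finite subset $Z$ of a smooth projective variety and a vector bundle $N$ on this variety, we define the {\em defect}
$$
\df_Z(N):=\frac1{\rk N}\dim\operatorname{coker}\Bigl(H^0(N)\to\bigoplus_{z\in Z}N_z\Bigr).
$$
The blow-up of $Z$ is denoted by $\beta$ and its exceptional divisor by $\Delta$. (On a curve, $\beta$ is the identity and $\Delta=Z$.)

We turn to vector bundles. A semistable bundle $F$ with $\mu(F)\le g-1$ contributes to the Clifford index of rank $\rk F$ if $h^0(F)\ge2\rk F$ \cite{ln}. We need a lower bound for the slope of such a bundle which does not depend on the rank. The next lemma is a form of the eigenvalue estimate of Arezzo, Ghigi and Loi \cite[Theorem 1.1]{agl}, which is based on \cite{bly} and \cite{w}. We include a proof.

\begin{lem}\label{lemagl}
Let $C$ be a curve of genus $g\ge2$ and $\lambda_1$ the first positive eigenvalue of the Laplacian of its hyperbolic metric. If $F$ is semistable with $h^0(F)\ge2\rk F$, then $\mu(F)\ge\frac12\lambda_1(g-1)$.
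\end{lem}

\begin{proof}
For a subspace $V\subset H^0(F)$, let $r(V)$ be the rank of the subsheaf which it generates. Among the non-zero $V$ minimising $r(V)/\dim V$, choose one of least dimension $v$. Let $E$ be the subsheaf generated by $V$ and $r$ its rank. Then $v\ge2r$, $\mu(E)\le\mu(F)$ and
\begin{equation}\label{eqstable}
r(V')>\frac rv\dim V'\quad\mbox{for}\quad0\ne V'\subsetneq V.
\end{equation}

Fix a hermitian metric on $V^*$. For $x\in C$, let $u_x$ span the line $\bigwedge^rE_x^*\subset\bigwedge^rV^*$. For $\gamma\in SL(V^*)$, put
$$
\Psi(\gamma):=\int_C\log\frac{|\gamma u_x|^2}{|u_x|^2},
$$
the integral being taken with respect to hyperbolic area. We claim that $\Psi$ has a minimum.

Let $A\ne0$ be hermitian of trace $0$ with eigenvalues $a_1\ge\cdots\ge a_v$. Let $s_1,\ldots,s_v\in V$ be dual to an orthonormal basis of eigenvectors, and put $V_i=\langle s_1,\ldots,s_i\rangle$ and $I=\{i\mid r(V_i)>r(V_{i-1})\}$. The Pl\"ucker coordinate $u_{x,I}$ is not identically zero, and \eqref{eqstable} gives
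$$
a_I:=\sum_{i\in I}a_i=\sum_{i<v}(a_i-a_{i+1})r(V_i)+a_vr>\frac rv\operatorname{tr}A=0.
$$
Hence
$$
\Psi(e^{tA})\ge2ta_I+\int_C\log\frac{|u_{x,I}|^2}{|u_x|^2}\longrightarrow\infty\quad\mbox{as }t\to\infty.
$$
Moreover $\Psi(e^{tA})$ is continuous in $(t,A)$, convex in $t$ and zero at $t=0$. By compactness of the unit sphere, $\Psi(e^A)>0$ for all $A$ outside a bounded set. The claim follows from the polar decomposition.

After changing the metric, we can suppose that the minimum is at the identity. Let $\Phi(x)$ be the orthogonal projection of $V^*$ onto $E_x^*$. The vanishing of the derivative of $\Psi$ says that $\Phi-\frac rv\operatorname{Id}$ has mean value $0$. In the Hilbert--Schmidt norm, we have $|\Phi-\frac rv\operatorname{Id}|^2=r(1-\frac rv)$, while $\int_C|d\Phi|^2=4\pi\deg E$ by the Chern--Weil formula for the subbundle $E^*\subset V^*\otimes\cO_C$. Since $C$ has area $4\pi(g-1)$, the variational definition of $\lambda_1$ gives
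$$
\lambda_1(g-1)\,r\Bigl(1-\frac rv\Bigr)\le\deg E.
$$
As $v\ge2r$, this proves the lemma.
\end{proof}

\begin{prop}\label{propcliff}
There is an integer $g_*$ such that, on a very general curve of genus $g\ge g_*$, every semistable bundle $F$ with $\mu(F)<\frac g{12}$ has $h^0(F)<2\rk F$.
\end{prop}

\begin{proof}
For any $\epsilon>0$, the Weil--Petersson probability that $\lambda_1>\frac3{16}-\epsilon$ tends to $1$ as $g\to\infty$ \cite{wx,lw}. So in every large genus there is a curve with $\lambda_1(g-1)\ge\frac g6$, and the assertion holds for this curve by Lemma \ref{lemagl}.

For fixed $r$ and $d$, consider the curves carrying a semistable bundle of rank $r$ and degree $d$ with $h^0\ge2r$. By boundedness they form a constructible subset of the moduli space. This subset is closed by semicontinuity of $h^0$ and the existence of semistable limits \cite{la}. We have just seen that it is a proper subset if $\frac dr<\frac g{12}$.
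\end{proof}

\section{Conditions imposed on canonical forms}\label{conditions}

In this section we suppose that all components of $\Gamma$ have genus at least $\max\{g_*,1200\}$. Our object is to bound $\df_Z(K(-P)_X)$ from above, where $P$ is an effective divisor of small degree. The usual vanishing theorems do not apply to this line bundle. We therefore compare it, one factor at a time, with a vector bundle having few sections per unit rank.

\begin{lem}\label{lemcomp}
Let $C$ be a component of $\Gamma$ of genus $g$, let $P$ be an effective divisor on $C$ of degree $\le\frac g{24}$ and put $\sigma=\left[\frac g{24}\right]-1$. Let $N$ be a bundle on $C$ with $h^1(N)=0$ and $h^0(N)\le\sigma\rk N$. Then, for any bundle $N'$ on a smooth projective variety $X'$ and any finite set $Z\subset C\times X'$,
$$
\df_Z(K(-P)\boxtimes N')\le\df_Z(N\boxtimes N')+\frac{h^0(N')}{\rk N'}.
$$
\end{lem}

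\begin{proof}
Evaluation defines a homomorphism of sheaves on $C$,
$$
H^0(N')\otimes\cO_C\to\bigoplus_{(x,x')\in Z}N'_{x'}\otimes\CC_x.
$$
Let $e$ be the length of its cokernel and write its kernel as $F^*$, so that $F$ is a bundle of rank $h^0(N')$. Tensoring by an arbitrary bundle $M$ on $C$ and taking cohomology, we get
\begin{equation}\label{eqdef}
\rk M\rk N'\cdot\df_Z(M\boxtimes N')=e\rk M+h^1(F^*\otimes M)-h^1(M)\rk F.
\end{equation}

Let $F'$ be the part of the Harder--Narasimhan filtration of $F$ with slopes $>\sigma$ and put $f:=\deg F'-\sigma\rk F'$. By Serre duality and Riemann--Roch,
$$
h^1(F^*\otimes N)\ge\chi(F'\otimes K\otimes N^*)=\deg F'\rk N-\chi(N)\rk F'\ge f\rk N.
$$
So \eqref{eqdef} gives
\begin{equation}\label{eqN}
\rk N'\cdot\df_Z(N\boxtimes N')\ge e+f.
\end{equation}

Now let $F_i$ be a Harder--Narasimhan factor of $F$. Choose an effective divisor $R$ of degree $\max\{0,[\mu(F_i)-\sigma]\}$. Then
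$$
\mu(F_i(P-R))<\sigma+1+\deg P\le\frac g{12},
$$
so $h^0(F_i(P))\le(2+\deg R)\rk F_i$ by Proposition \ref{propcliff}. Adding these inequalities, we obtain $h^0(F(P))\le2\rk F+f$. Since $h^1(K(-P))\ge1$, it follows from \eqref{eqdef} that
$$
\rk N'\cdot\df_Z(K(-P)\boxtimes N')\le e+f+\rk F.
$$
Together with \eqref{eqN}, this is the required inequality.
\end{proof}

The bundles $N$ will be obtained from positive characteristic. The comparison of ordinary and Frobenius powers of an ideal which we use is that of \cite{ms}.

\begin{lem}\label{lemfrob}
Let $Z\subset X$ be finite and let $A=A_1\boxtimes\cdots\boxtimes A_k$, where $A_j$ is a line bundle of degree $\sigma_j>0$ on $X_j$. If $\beta^*A-k\Delta$ is ample, then there exist bundles $N_j$ on $X_j$ such that
$$
h^1(N_j)=0,\quad h^0(N_j)\le\sigma_j\rk N_j,\quad\df_Z(N_1\boxtimes\cdots\boxtimes N_k)=0.
$$
\end{lem}

\begin{proof}
Choose a finitely generated subring $R\subset\CC$ over which the $X_j$, the $A_j$ and the points of $Z$ are defined. After localising, we can suppose that $R$ is regular, that the curves are smooth and projective over $R$, that the points of $Z$ are disjoint sections and that $\beta^*A-k\Delta$ is relatively ample. We reduce modulo a maximal ideal of $R$, with finite residue field $\FF$, and keep the same notation.

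Let $q$ be a large power of $|\FF|$. By Serre vanishing, $H^1(q(\beta^*A-k\Delta))=0$, so $H^0(A^q)$ maps onto $A^q\otimes\cO_X/I_Z^{kq}$. Since $I_Z$ is locally generated by $k$ elements, $I_Z^{kq}$ is contained in the ideal $I_Z^{[q]}$ generated by $q$-th powers of elements of $I_Z$. Hence
\begin{equation}\label{eqfrob}
H^0(A^q)\to A^q\otimes\cO_X/I_Z^{[q]}
\end{equation}
is surjective. Let $N_j$ be the direct image of $A_j^q$ by the $q$-th power Frobenius of $X_j$. This is a bundle of rank $q$ with $h^1(N_j)=0$ and $h^0(N_j)=q\sigma_j+1-g_j\le q\sigma_j$. Moreover $N_1\boxtimes\cdots\boxtimes N_k$ is the direct image of $A^q$ by the Frobenius of $X$, and its evaluation map at $Z$ is \eqref{eqfrob}. So the assertion holds over $\FF$.

Let $\widehat R$ be the completion of $R$ at the chosen maximal ideal. Deformations of bundles on curves are unobstructed, so, by Grothendieck's existence theorem, the $N_j$ lift to bundles over $\widehat R$. Since $h^1(N_j)=0$, their spaces of sections commute with base change, and the evaluation map stays surjective by Nakayama's lemma. Finally $\widehat R$ is a domain which contains the countable ring $R$ and has the cardinality of $\CC$. It therefore embeds in $\CC$ over $R$, and we obtain the required bundles by base change.
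\end{proof}

\begin{prop}\label{propupper}
Let $Z\subset X$ be a finite set such that $\beta^*L_X-m\Delta$ is nef for some $m>100k$. Let $P$ be an effective divisor on $\Gamma$ which has degree $\le\frac{g_j}{24}$ on each $X_j$. Then
$$
\df_Z(K(-P)_X)\le\sum_{j=1}^k\frac G{g_j}.
$$
\end{prop}

\begin{proof}
Take $A_j$ of degree $\sigma_j=\left[\frac{g_j}{24}\right]-1$. Since $g_j\ge1200$, we have $\sigma_j\ge\frac{g_j}{25}$, so $A-\frac1{100}L_X$ is nef. Hence $\beta^*A-\frac m{100}\Delta$ is nef. On the other hand, $\beta^*A-t\Delta$ is ample for small $t>0$. As $\frac m{100}>k$, it follows that $\beta^*A-k\Delta$ is ample.

Let $N_j$ be given by Lemma \ref{lemfrob} and replace the factors of $K(-P)_X$ successively by $N_1,\ldots,N_k$. By Lemma \ref{lemcomp}, the $j$-th replacement lowers the defect by at most
$$
\prod_{i<j}\frac{h^0(N_i)}{\rk N_i}\prod_{i>j}h^0(X_i,K(-P))\le\frac G{g_j}.
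$$
After the last replacement the defect is $0$.
\end{proof}

\section{Relations from Schiffer variations}\label{relations}

In this section we suppose that all components of $\Gamma$ have genus $\ge2k$. We say that morphisms $\pi_j:Y\to X_j$ $(0\le j\le k)$ from a curve $Y$ are {\em admissible} if
\begin{itemize}
\item they are non-constant and pairwise distinct,
\item $X_1,\ldots,X_k$ are components of $\Gamma$,
\item $X_0$ is either $\PP^1$ or a component of $\Gamma$.
\end{itemize}
As before, $X=X_1\times\cdots\times X_k$. For $t\in X_0$, we write
$$
Z_t:=(\pi_1,\ldots,\pi_k)(\pi_0^{-1}(t))\subset X.
$$
These sets do not change if $Y$ is replaced by the normalisation of its image in $X_0\times X$, and we shall assume that this has been done. Then all but finitely many $t$ have the following properties: $\pi_0$ is unramified over $t$, the map $\pi_0^{-1}(t)\to Z_t$ is bijective, the coordinates of each point of $Z_t$ are distinct points of $\Gamma\setminus Q$, and $t\notin Q$. We call such points $t$ {\em good}.

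We shall find linear relations between the values of canonical forms on two of the sets $Z_t$. The method is that of taking traces of holomorphic forms \cite{mu}, applied over moduli as in the theory of infinitesimal invariants of zero-cycles \cite{v,gg}.

Take the families of Lemma \ref{lemdef} and consider the exact sequence
$$
0\to T_\Gamma\to T_{\cC}|_\Gamma\to T_oB\otimes\cO_\Gamma\to0.
$$
Let $\Theta$ be the space of those sections $\theta$ of $T_{\cC}|_\Gamma+T_\Gamma(Q)$ which project to the same vector $b(\theta)\in T_oB$ on all components of $\Gamma$. A polar part in $T_\Gamma(Q)|_Q$ and a vector $b$ come from such a section precisely when their classes in $H^1(T_\Gamma)$ cancel, and the section is then unique. By Lemma \ref{lemdef}(ii), taking polar parts is therefore an isomorphism $\Theta\simeq H^0(T_\Gamma(Q)|_Q)$. So $\Theta$ has a basis $\theta_p$ $(p\in Q)$, where $\theta_p$ has a simple vertical pole at $p$ and no other pole. The vector $b(\theta_p)$ is the Schiffer variation at $p$. Note that
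\begin{equation}\label{eqvert}
H^0(L)=\{\theta\in\Theta\mid b(\theta)=0\}.
\end{equation}

Let $\cX_0\to B$ be the family deforming $X_0$. If $X_0=\PP^1$, we define $\theta$ along $X_0$ to be the vector field $(0,b(\theta))$ of $\cX_0=\PP^1\times B$. In either case there is a unique meromorphic section $\tilde\theta$ of $T_{\cY}|_Y$ with $d\Pi_0(\tilde\theta)=\pi_0^*\theta$. For $1\le j\le k$, the difference
$$
\nu_j(\theta):=\pi_j^*\theta-d\Pi_j(\tilde\theta)
$$
projects to $0$ in $T_oB$, so it is a meromorphic section of $\pi_j^*T_\Gamma$. For $\theta_1,\ldots,\theta_k\in\Theta$, we put
$$
\rho(\theta_1,\ldots,\theta_k):=\sum_{\tau\in S_k}\sgn(\tau)\,\nu_1(\theta_{\tau(1)})\otimes\cdots\otimes\nu_k(\theta_{\tau(k)}).
$$
This is a meromorphic section of the pullback of $K_X^*$ to $Y$. It is multilinear in the $\theta_a$ and regular over every good point of $X_0$.

\begin{lem}\label{lemtrace}
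Let $P\subset Q$, let $p_1,\ldots,p_k\in P$ and let $\omega\in H^0(K(-P)_X)$. Then
$$
\sum_{z\in Z_t}\langle\omega,\rho(\theta_{p_1},\ldots,\theta_{p_k})\rangle(z)
$$
has the same value for all good $t$.
\end{lem}

\begin{proof}
We can suppose that $\omega=\omega_1\otimes\cdots\otimes\omega_k$ and, since $\rho$ is alternating, that the $p_a$ are distinct. As $H^0(T_\Gamma(p_1+\cdots+p_k))=0$, the vectors $b(\theta_{p_a})$ are independent. For this proof, replace $B$ by a $k$-dimensional submanifold tangent to them.

Define a section $\tilde\omega_j$ of $\Omega^1_{\cC}|_{X_j}$ by requiring that it restricts to $\omega_j$ on $T_{X_j}$ and vanishes on every $\theta_{p_a}$. It is clearly holomorphic away from the $p_a$. If $p_a\in X_j$ and $x$ is a local coordinate at $p_a$, then $\theta_{p_a}-cx^{-1}\partial_x$ is a holomorphic lift of $b(\theta_{p_a})$ for some constant $c$. The value of $\tilde\omega_j$ on this lift is $-cx^{-1}\omega_j(\partial_x)$, which is holomorphic because $\omega_j(p_a)=0$. So $\tilde\omega_j$ is holomorphic everywhere, and
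$$
\alpha:=\Pi_1^*\tilde\omega_1\wedge\cdots\wedge\Pi_k^*\tilde\omega_k\in H^0(\Omega^k_{\cY}|_Y).
$$
By the definition of $\nu_j$,
$$
\alpha(\tilde\theta_{p_1},\ldots,\tilde\theta_{p_k})=(-1)^k\langle\omega,\rho(\theta_{p_1},\ldots,\theta_{p_k})\rangle.
$$

The trace $\Pi_{0*}\Omega^k_{\cY}\to\Omega^k_{\cX_0}$ is $\cO_{\cX_0}$-linear and $\Pi_0$ is finite, so we have a holomorphic section $\Tr\alpha$ of $\Omega^k_{\cX_0}|_{X_0}$. Up to sign, the sum in the statement is the value at $t$ of the function $(\Tr\alpha)(\theta_{p_1},\ldots,\theta_{p_k})$. If $X_0=\PP^1$, this function has no poles. Otherwise it has at most $k$ poles, all simple, while $\gon(X_0)>k$. In both cases it is constant.
\end{proof}

We have no formula for the individual sections $\rho(\theta_{p_1},\ldots,\theta_{p_k})$. However, we can estimate the dimension of their span by means of \eqref{eqvert}. Let $\Sigma\subset S_k$ be the group of permutations $\tau$ with $X_{\tau(j)}=X_j$ for all $j$. It acts on $X$ by permuting the coordinates. When $X_0=\PP^1$, we interpret $L(-t)$ as $L$.

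\begin{lem}\label{lemspan}
Suppose that $t$ is good and that $\Sigma Z_t$ imposes independent conditions on $L(-t)_X$. Then the restrictions to $Z_t$ of the $\rho(\theta_{p_1},\ldots,\theta_{p_k})$, with $p_1,\ldots,p_k\in Q$, span a space of dimension at least $|Z_t|/k!$.
\end{lem}

\begin{proof}
Take $v_a\in H^0(X_a,L(-t))$ and extend it by zero to $\Gamma$. By \eqref{eqvert} and multilinearity, the span contains the restriction of $\rho(v_1,\ldots,v_k)$. Now $\tilde v_a$ vanishes on $\pi_0^{-1}(t)$, so $\nu_j(v_a)(z)=v_a(z_j)$ for $z=(z_1,\ldots,z_k)\in Z_t$. It follows that, for every $s\in H^0(L(-t)_X)$, the span contains the antisymmetrisation
$$
z\mapsto\sum_{\tau\in\Sigma}\sgn(\tau)\,s(\tau z),
$$
where the fibres at $z$ and $\tau z$ are identified by reordering the tensor factors.

Given $z\in Z_t$, choose $s$ non-zero at $z$ and zero at all other points of $\Sigma Z_t$. The stabiliser of $z$ is trivial, since its coordinates are distinct. So the antisymmetrisation of $s$ is non-zero at $z$ and vanishes on $Z_t\setminus\Sigma z$. The result follows, as $Z_t$ meets at least $|Z_t|/k!$ orbits.
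\end{proof}

\begin{prop}\label{proplower}
Let $W$ be a disjoint union of an even number of sets $Z_t$, each satisfying the hypotheses of Lemma \ref{lemspan}. Let $Q=Q_1\sqcup\cdots\sqcup Q_m$ be a partition. Then there is a union $P$ of at most $k$ of the $Q_a$ such that
$$
\df_W(K(-P)_X)\ge\frac{|W|}{2\,k!\,m^k}.
$$
\end{prop}

\begin{proof}
The sets $Z_t$ all have $\deg\pi_0$ elements. Arrange them in pairs. To a pair $Z_t,Z_{t'}$ and points $p_1,\ldots,p_k\in Q$, we associate the vector in $\bigoplus_{z\in W}(K_X^*)_z$ which is equal to $\rho(\theta_{p_1},\ldots,\theta_{p_k})$ on $Z_t$, to its negative on $Z_{t'}$ and to $0$ elsewhere. By Lemma \ref{lemspan}, these vectors span a space of dimension at least $\frac{|W|}{2\,k!}$.

Hence, for one of the $m^k$ choices of $(a_1,\ldots,a_k)$, the vectors with $p_i\in Q_{a_i}$ for all $i$ span a space of dimension at least $\frac{|W|}{2\,k!\,m^k}$. Put $P=Q_{a_1}\cup\cdots\cup Q_{a_k}$. The bundles $K(-P)_X$ and $K_X$ coincide near $W$, and by Lemma \ref{lemtrace} these vectors annihilate the image of $H^0(K(-P)_X)$.
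\end{proof}

\section{The lower bound}\label{bound}

Fix $n\ge1$ and put
$$
m:=200n,\qquad D:=5\,n!\,m^n,\qquad g_0:=\max\{g_*,D^{2^n+1}\}.
$$
Throughout this section, all components of $\Gamma$ have genus $\ge g_0$. In particular, the results of Sections \ref{conditions} and \ref{relations} apply for $k\le n$.

\begin{theorem}\label{thmfibre}
Let $0\le k\le n$ and let $\pi_0,\ldots,\pi_k$ be admissible morphisms from a curve $Y$. Then, for all but finitely many $t\in X_0$,
$$
h(Z_t)\ge D^{1-2^k}g_1\cdots g_k.
$$
In particular, $\deg\pi_0\ge D^{1-2^k}g_1\cdots g_k$.
\end{theorem}

For $k=0$, $X$ is a point and $h(Z_t)=1$. So let $k\ge1$ and suppose that the theorem holds for all admissible morphisms with a smaller value of $k$. Put
$$
b:=D^{1-2^{k-1}},\qquad\epsilon:=\frac bD.
$$
The inductive hypothesis holds with the constant $b$, and we have to prove the theorem with the constant $\epsilon b$. Note that
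\begin{equation}\label{eqconst}
4\,n!\,\epsilon\,m^n<b\quad\mbox{and}\quad\epsilon g_0>n\cdot n!\,m^n.
\end{equation}
We divide the proof into several lemmas. In the first three, $X$ is any product of $l$ components of $\Gamma$, where $1\le l\le k$, and $G$ is the product of their genera.

\begin{lem}\label{lemcurve}
Let $Y'\subset X$ be an irreducible curve whose $l$ projections to $\Gamma$ are non-constant and pairwise distinct. Then $h(Y')\ge bG$.
\end{lem}

\begin{proof}
Apply the inductive hypothesis to the normalisation of $Y'$, with the last projection in the role of $\pi_0$. It shows that the fibre of $Y'$ over a general point of $X_l$ has $h\ge bG/g_l$. Any $g_l$ points of $X_l$ impose independent conditions on $L$, so the result follows from \eqref{eqslices}.
\end{proof}

We say that a finite set $Z\subset X$ is {\em $\eta$-sparse} if the coordinates of each of its points are distinct points of $\Gamma$ and if, for every $I\ne\emptyset$, each $I$-slice contains at most $\eta G_I$ points of $Z$. This includes the condition $|Z|\le\eta G$.

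\begin{lem}\label{lemnef}
If $Z\subset X$ is $4\,n!\,\epsilon$-sparse, then $\beta^*L_X-m\Delta$ is nef.
\end{lem}

\begin{proof}
This class is positive on curves in $\Delta$ and on curves disjoint from $\Delta$. It remains to show that
\begin{equation}\label{eqsesh}
L_X\cdot Y'\ge m\sum_{z\in Z}\operatorname{mult}_zY'
\end{equation}
for every irreducible curve $Y'\subset X$ meeting $Z$.

Let $I$ be the set of indices for which the projection of $Y'$ is non-constant. Then $Y'$ lies in an $I$-slice, which we identify with $X_I$. The projections are pairwise distinct because $Y'$ meets $Z$. By Lemma \ref{lemcurve}, the sections of $L_{X_I}$ vanishing on $Y'$ form a subspace of codimension at least $bG_I$. Those vanishing to order $m$ at each point of $Z\cap X_I$ form a subspace of codimension at most
$$
m^n|Z\cap X_I|\le4\,n!\,\epsilon\,m^nG_I<bG_I.
$$
So some section in the second subspace does not vanish identically on $Y'$. Intersecting its divisor with $Y'$ gives \eqref{eqsesh}.
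\end{proof}

\begin{lem}\label{lemindep}
If $Z\subset X$ is $4\,n!\,\epsilon$-sparse, then $Z$ imposes independent conditions on $L_X$, and on $L(-t)_X$ for every $t\in\Gamma$.
\end{lem}

\begin{proof}
Let $M$ be one of these line bundles. Since $m\ge2l$, the class $M-K_X-\frac lmL_X$ has degree at least $4g_j-1-(2g_j-2)-2g_j=1$ on the $j$-th factor, so it is ample. By Lemma \ref{lemnef},
$$
\beta^*(M-K_X)-l\Delta=\frac lm(\beta^*L_X-m\Delta)+\beta^*\Bigl(M-K_X-\frac lmL_X\Bigr)
$$
is nef and big. The canonical class of the blow-up is $\beta^*K_X+(l-1)\Delta$. So $H^1(\beta^*M-\Delta)=0$ by the Kawamata--Viehweg vanishing theorem \cite[Theorem 4.3.1]{pag}, and this implies the assertion.
\end{proof}

We now return to the morphisms of Theorem \ref{thmfibre}, with $X=X_1\times\cdots\times X_k$ and $Y$ birational to its image in $X_0\times X$. For $\emptyset\ne I\subset\{1,\ldots,k\}$ with complement $J$, let $\delta_I$ be the degree of $Y$ over its image in $X_0\times X_J$. For all but finitely many $t$, every $I$-slice which meets $Z_t$ contains exactly $\delta_I$ points of $Z_t$. From now on we include this, for all $I$, in the definition of a good point.

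\begin{lem}\label{lemnotsparse}
There exists $I\ne\emptyset$ such that $\delta_I>\epsilon G_I$.
\end{lem}

\begin{proof}
Suppose not. Then $Z_t$ is $\epsilon$-sparse for every good $t$. It follows that $\Sigma Z_t$ is $k!\,\epsilon$-sparse, so the hypotheses of Lemma \ref{lemspan} hold by Lemma \ref{lemindep}.

Put $\delta=\deg\pi_0$. Since $\delta=|Z_t|\le\epsilon G$, there is an integer $r$ with $\epsilon G\le r\delta\le2\epsilon G$. All the $\pi_j$ are finite. So we can choose good points $t_1,\ldots,t_{2r}$ successively in such a way that no point of $\Gamma$ occurs as a coordinate in two of the sets $Z_{t_i}$. Let $W$ be the union of these sets. Then
$$
2\epsilon G\le|W|\le4\epsilon G,
$$
and a slice other than $X$ itself meets at most one $Z_{t_i}$. Hence $W$ is $4\epsilon$-sparse and Lemma \ref{lemnef} applies to it.

Choose a partition $Q=Q_1\sqcup\cdots\sqcup Q_m$ such that each part has at most $\frac{6g}m+1$ points on each component of genus $g$. Let $P$ be given by Proposition \ref{proplower}. Its degree on $X_j$ is at most
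$$
n\Bigl(\frac{6g_j}m+1\Bigr)=\frac{3g_j}{100}+n\le\frac{g_j}{24}.
$$
Propositions \ref{proplower} and \ref{propupper} therefore give
$$
\frac{\epsilon G}{k!\,m^k}\le\df_W(K(-P)_X)\le\frac{kG}{g_0},
$$
which contradicts \eqref{eqconst}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmfibre}]
By Lemma \ref{lemnotsparse}, there is a minimal non-empty set $I$ with $\delta_I>\epsilon G_I$. Let $J$ be its complement and let $t$ be good.

In each $I$-slice meeting $Z_t$, select $[\epsilon G_I]+1$ points of $Z_t$. Since $\epsilon G_I\ge1$ and $I$ is minimal, these form a $2\epsilon$-sparse subset of $X_I$. By Lemma \ref{lemindep}, they impose independent conditions on $L_{X_I}$. So every non-empty fibre of $Z_t$ over $X_J$ has $h\ge\epsilon G_I$.

Now apply the inductive hypothesis to $\pi_0$ and the $\pi_j$ with $j\in J$. For all but finitely many $t$, the image of $Z_t$ in $X_J$ has $h\ge bG_J$, so it contains at least $bG_J$ points imposing independent conditions on $L_{X_J}$. By \eqref{eqslices},
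$$
h(Z_t)\ge bG_J\cdot\epsilon G_I=D^{1-2^k}G.
$$
The last assertion holds because $\deg\pi_0\ge|Z_t|\ge h(Z_t)$.
\end{proof}

\section{Symmetric products and products}\label{products}

We first remove the restriction on the genera.

\begin{theorem}\label{thmmain}
For every $n\ge1$ there is a constant $c_n>0$ with the following property. Let $C_1,\ldots,C_s$ be very general curves of genus $\ge2$. Suppose that a curve $Y$ possesses $n$ distinct non-constant morphisms $\pi_j:Y\to X_j$, where each $X_j$ is one of $C_1,\ldots,C_s$ and has genus $g_j$. Then
$$
\gon(Y)\ge c_n\,g_1\cdots g_n\quad\mbox{and}\quad\deg\pi_1\ge c_n\,g_2\cdots g_n.
$$
\end{theorem}

\begin{proof}
With $D$ and $g_0$ as in Section \ref{bound}, put $c_n:=D^{1-2^n}g_0^{-n}$. Let $\Gamma$ be the union of those $C_i$ which have genus $\ge g_0$ and let $J=\{j\mid g_j\ge g_0\}$. We apply Theorem \ref{thmfibre} to the $\pi_j$ with $j\in J$ and a morphism $\pi_0:Y\to\PP^1$ of least degree. This gives
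$$
\gon(Y)\ge D^{1-2^n}\prod_{j\in J}g_j\ge c_n\,g_1\cdots g_n.
$$
If $1\in J$, the second inequality follows in the same way, with $\pi_1$ in the role of $\pi_0$. If $1\notin J$, it follows from the first, since $\gon(Y)\le\gon(X_1)\deg\pi_1\le g_1\deg\pi_1$.
\end{proof}

\begin{rem}\label{remsharp}
Both bounds have the correct order. To see this, choose pairwise distinct morphisms $f_j:X_j\to\PP^1$ of degree $\left[\frac{g_j+3}2\right]$. Let $Y$ be the normalisation of a component of their fibre product. The projections $\pi_j$ are distinct, since $\pi_i=\pi_j$ would imply $f_i=f_j$. Moreover $\gon(Y)\le\prod_j\deg f_j$ and $\deg\pi_1\le\prod_{j\ge2}\deg f_j$.
\end{rem}

\begin{theorem}\label{thmsym}
If $C$ is a very general curve of genus $g\ge2$, then
$$
\frac{c_n}{n!}\,g^n\le\cg(C^{(n)})\le\left[\frac{g+3}2\right]^n.
$$
\end{theorem}

\begin{proof}
Two general points of $C^{(n)}$ are reduced divisors with disjoint supports. Let $Y'\subset C^{(n)}$ be any irreducible curve containing two such divisors, and let $Y$ be the normalisation of a component of its inverse image in $C^n$ which dominates $Y'$. Then $Y\to Y'$ is surjective of degree at most $n!$, so $\gon(Y)\le n!\gon(Y')$. The $n$ projections $Y\to C$ are distinct because the divisors are reduced, and non-constant because the supports are disjoint. The lower bound now follows from Theorem \ref{thmmain}.

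A morphism $C\to\PP^1$ of degree $d$ induces a morphism $C^{(n)}\to(\PP^1)^{(n)}=\PP^n$ of degree $d^n$. So the upper bound follows from \eqref{eqirr}.
\end{proof}

\begin{theorem}\label{thmprod}
Let $C_1,\ldots,C_n$ be very general curves of genera $g_1,\ldots,g_n\ge2$. Then every curve dominating all of them has gonality at least $c_n\,g_1\cdots g_n$, and
$$
c_n\prod_{j=1}^ng_j\le\cg(C_1\times\cdots\times C_n)\le\prod_{j=1}^n\left[\frac{g_j+3}2\right].
$$
\end{theorem}

\begin{proof}
The first assertion is the case $X_j=C_j$ of Theorem \ref{thmmain}. It gives the lower bound, since an irreducible curve through two general points dominates every factor. For the upper bound, apply \eqref{eqirr} to a product of pencils of least degree.
\end{proof}

\begin{cor}\label{cordom}
Let $V$ be an irreducible projective variety with a dominant rational map to $C^{(n)}$, where $C$ is a very general curve of genus $g\ge2$. Then
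$$
\irr(V)\ge\cg(V)\ge\frac{c_n}{n!}\,g^n.
$$
\end{cor}

\begin{proof}
A curve through two general points of $V$ maps to a curve through two general points of $C^{(n)}$. The gonality of the image is not greater than that of the curve.
\end{proof}

\section{Further comments and open problems}\label{further}

The most obvious problem left open by Section \ref{products} is that of the constants.

\begin{ques}
For very general $C$ and fixed $n$, does $g^{-n}\cg(C^{(n)})$ have a limit as $g\to\infty$? If so, what is it?
\end{ques}
\noindent{\bf Comment.} The upper bound of Theorem \ref{thmsym} is not optimal for $n=2$. A plane model of degree $d$ defines a rational map of degree $\binom d2$ from $C^{(2)}$ to the dual plane (see \cite{b}). This gives asymptotically $\frac29g^2$ in place of $\frac14g^2$.

\begin{ques}
Is the upper bound of Theorem \ref{thmprod} attained when the genera are large?
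\end{ques}
\noindent{\bf Comment.} The inequality conjectured by Mercat \cite{me} would allow one to replace $\frac g{12}$ by $\frac g2$ in Proposition \ref{propcliff}. This alone would not be enough, since constant factors are also lost in Proposition \ref{proplower} and Lemma \ref{lemnef}.

\medskip
One can also let $n$ grow with $g$.

\begin{ques}
Does the connecting gonality of the Jacobian of a very general curve of genus $g$ grow faster than every power of $g$?
\end{ques}
\noindent{\bf Comment.} The Jacobian is birational to $C^{(g)}$. Our constant $c_n$ is doubly exponentially small in $n$, so Theorem \ref{thmsym} gives no information in this case.

\begin{thebibliography}{99}
\bibitem{agl} C. Arezzo, A. Ghigi and A. Loi: \emph{Stable bundles and the first eigenvalue of the Laplacian}. J. Geom. Anal. 17 (2007), 375--386.
\bibitem{b} F. Bastianelli: \emph{On symmetric products of curves}. Trans. Amer. Math. Soc. 364 (2012), 2493--2519.
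\bibitem{bdelu} F. Bastianelli, P. De Poi, L. Ein, R. Lazarsfeld and B. Ullery: \emph{Measures of irrationality for hypersurfaces of large degree}. Compos. Math. 153 (2017), 2368--2393.
\bibitem{bp} F. Bastianelli and N. Picco: \emph{Moving curves of least gonality on symmetric products of curves}. Preprint.
\bibitem{bly} J.-P. Bourguignon, P. Li and S.-T. Yau: \emph{Upper bound for the first eigenvalue of algebraic submanifolds}. Comment. Math. Helv. 69 (1994), 199--207.
\bibitem{cm} N. Chen and O. Martin: \emph{Rational maps from products of curves to surfaces with $p_g=q=0$}. arXiv:2111.08194.
\bibitem{cm2} N. Chen and O. Martin: \emph{A primer on measures of irrationality}. arXiv:2509.03783.
\bibitem{gg} M. Green and P. Griffiths: \emph{An interesting $0$-cycle}. Duke Math. J. 119 (2003), 261--313.
\bibitem{imz} E. Izadi, O. Martin and J. Zhang: \emph{On some birational invariants of symmetric squares of curves}. arXiv:2612.00298.
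\bibitem{ln} H. Lange and P. E. Newstead: \emph{Clifford indices for vector bundles on curves}. arXiv:0811.4680.
\bibitem{la} S. G. Langton: \emph{Valuative criteria for families of vector bundles on algebraic varieties}. Ann. of Math. 101 (1975), 88--110.
\bibitem{pag} R. Lazarsfeld: \emph{Positivity in Algebraic Geometry I}. Springer, 2004.
\bibitem{lm} R. Lazarsfeld and O. Martin: \emph{Measures of association between algebraic varieties}. arXiv:2112.00785.
\bibitem{lw} M. Lipnowski and A. Wright: \emph{Towards optimal spectral gaps in large genus}. arXiv:2103.07496.
\bibitem{me} V. Mercat: \emph{Clifford's theorem and higher rank vector bundles}. Internat. J. Math. 13 (2002), 785--796.
\bibitem{mu} D. Mumford: \emph{Rational equivalence of $0$-cycles on surfaces}. J. Math. Kyoto Univ. 9 (1969), 195--204.
\bibitem{ms} M. Musta\c t\u a and K. Schwede: \emph{A Frobenius variant of Seshadri constants}. Math. Ann. 358 (2014), 861--878.
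\bibitem{v} C. Voisin: \emph{Variations de structure de Hodge et z\'ero-cycles sur les surfaces g\'en\'erales}. Math. Ann. 299 (1994), 77--103.
\bibitem{w} X. Wang: \emph{Balance point and stability of vector bundles over a projective manifold}. Math. Res. Lett. 9 (2002), 393--411.
\bibitem{wx} Y. Wu and Y. Xue: \emph{Random hyperbolic surfaces of large genus have first eigenvalues greater than $\frac3{16}-\epsilon$}. arXiv:2102.05581.
\end{thebibliography}

\end{document}
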